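\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\thr}{\varsigma}
\newcommand{\lie}{\mathfrak}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Spectral multipliers on $3$-step groups]{Spectral multipliers on $3$-step groups: the homogeneous dimension is sharp up to a constant}
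\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\opL$ be a homogeneous sub-Laplacian on a stratified group of topological dimension $d$ and homogeneous dimension $Q$. The order of smoothness needed in a Mihlin--H\"ormander theorem for $\opL$ lies between $d/2$ and $Q/2$. The upper bound, due to Christ and to Mauceri and Meda, has been lowered on many groups. We prove that in general it is sharp up to an absolute constant: there are $3$-step groups, with $Q-d$ arbitrarily large, on which every homogeneous sub-Laplacian requires at least $Q/2-50$ derivatives. On the same groups the $L^p$ exponents of the Schr\"odinger and wave propagators and of the Bochner--Riesz means equal $Q|1/p-1/2|$ up to the same constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a stratified group with Lie algebra $\lie{g}=\lie{g}_1\oplus\dots\oplus\lie{g}_m$. Its topological dimension is $d=\sum_j\dim\lie{g}_j$ and its homogeneous dimension is $Q=\sum_j j\dim\lie{g}_j$. A basis of $\lie{g}_1$ defines a homogeneous sub-Laplacian $\opL=-\sum_j X_j^2$. A basic problem is to decide how smooth a bounded function $F$ must be for $F(\opL)$ to be bounded on $L^p(G)$. Smoothness is measured by
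\[
\|F\|_{L^q_{s,\mathrm{sloc}}}=\sup_{t\geq0}\|F(t\,\cdot)\,\chi\|_{L^q_s},
\]
where $0\neq\chi\in C_c^\infty((0,\infty))$ and $L^q_s$ is a Sobolev space. Following \cite{MM16}, let $\thr(\opL)$ be the infimum of the $s$ for which $\|F\|_{L^2_{s,\mathrm{sloc}}}$ controls the weak type $(1,1)$ norm of $F(\opL)$. Let $\thr_-(\opL)$ be the infimum of the $s$ for which $\|F\|_{L^\infty_{s,\mathrm{sloc}}}$ controls $\|F(\opL)\|_{p\to p}$ for every $p\in(1,\infty)$. Interpolation gives $\thr_-(\opL)\leq\thr(\opL)$. On $\R^d$ both numbers equal $d/2$. The general sufficient condition is that of \cite{Ch,MaMe}.

\begin{thm}[Christ, Mauceri and Meda]\label{thm:cmm}
On every stratified group, $\thr(\opL)\leq Q/2$.
\end{thm}

M\"uller and Stein \cite{MS} and Hebisch \cite{He} found that on Heisenberg groups $Q$ can be replaced by $d$. The same was later shown for many other $2$-step groups (see, e.g., \cite{MM14}), and recently for the Engel group \cite{HY}. For arbitrary $2$-step groups the following was proved in \cite{MM16}, where the case of higher step was raised as a problem.

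\begin{thm}[Martini and M\"uller]
On every $2$-step stratified group, $d/2\leq\thr_-(\opL)\leq\thr(\opL)<Q/2$.
\end{thm}

The lower bound holds in every step \cite{MMN}, and for a long time $d/2$ was the expected value. Yang \cite{Y} has now constructed a $2$-step group on which the threshold exceeds $d/2$ and depends on the choice of $\opL$. Related results on the wave equation, and references to concurrent work in step two, are in \cite{MM26}.

These results leave open how far Theorem \ref{thm:cmm} is from the truth. Even if $Q$ cannot be replaced by $d$, one might expect a gain that becomes large with $Q-d$. We show that there is no such gain, already in step three.

\begin{thm}\label{thm:main}
For every integer $N\geq2$ there is a $3$-step stratified group $G_N$, with
\[
4N\leq d\leq 4N+44,\qquad 6N\leq Q\leq 6N+83,
\]
on which every homogeneous sub-Laplacian $\opL$ satisfies
\[
Q/2-50\leq\thr_-(\opL)\leq\thr(\opL)\leq Q/2.
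\]
\end{thm}

The lower bound comes from explicit multipliers, and it has a counterpart for each $p$.

\begin{thm}\label{thm:lp}
Let $\opL$ be a homogeneous sub-Laplacian on $G_N$ and let $p\in[1,\infty]$.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item If $\gamma>0$ and $0\neq\chi\in C_c^\infty((0,\infty))$, then, for all large $t$,
\[
\|e^{it\opL^\gamma}\chi(\opL)\|_{p\to p}\gtrsim t^{Q|1/p-1/2|-49}.
\]
\item If $\alpha\geq0$ and $(1-\opL)_+^\alpha$ is bounded on $L^p(G_N)$, then $\alpha\geq Q|1/p-1/2|-50$.
\end{enumerate}
\end{thm}

On every stratified group, the norm in (i) is $O(t^{Q|1/p-1/2|+\epsilon})$ and the operator in (ii) is bounded for $\alpha>Q|1/p-1/2|$. This follows from \eqref{eq:weighted} below and interpolation. So both statements are optimal up to the additive constant. In particular, for each fixed $p\neq2$, the necessary condition $s\geq d|1/p-1/2|$ of \cite{MMN} falls short of being sufficient by an arbitrarily large amount. Taking products with a fixed group gives examples with $Q/2-\thr_-(\opL)$ bounded and $Q-d$ unbounded in every step $m\geq3$.

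The lower bound of \cite{MM16} uses one nondegenerate critical point of a phase function. Ours uses exponentially many trajectories of a chaotic flow. In Section \ref{sec:group} we construct $G_N$ and a representation in which $\opL$ reduces to a semiclassical operator with a polynomial symbol $h$ and Planck constant $T^{-2}$. The flow of $h$ has a horseshoe of nearly full dimension in $\C^N$ (Section \ref{sec:dynamics}). This gives about $T^{2N}$ wave packets, each of which spreads evenly over about $T^N$ phase space cells in both the past and the future (Section \ref{sec:packets}). An element of $G_N$ essentially determines both the initial and the final cell, and hence the packet. Testing the convolution kernel against all the packets at once (Section \ref{sec:duality}) then bounds its $L^1$ norm below by about $T^{2N}\cdot T^{N}$.

Geometrically, the orbits of $h$ describe abnormal curves in $G_N$. The propagation of waves along such curves was studied in \cite{Mo,Sa,CL}, and Hakavuori \cite{Ha} showed that they can carry arbitrary polynomial dynamics. Our reduction to a scalar equation is a form of space-adiabatic perturbation theory \cite{PST}, and the horseshoe is built by the anti-integrable method of \cite{AA}. The propagation of coherent states follows \cite{CR} (see also \cite{CNT}). The resulting bound is in the spirit of the hyperbolic dispersion estimates of \cite{An,NZ}. We prove the versions that we need.

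We do not determine the exact threshold on $G_N$, and the constant $50$ has not been optimized. It would be interesting to know the best constant, and whether the gap can remain bounded while $Q/d\to\infty$.

\section{The groups and the reduced equation}\label{sec:group}

Fix $N\geq2$ and put $n=N+2$. We write points of $\R^{2n}$ as $(\zeta,\eta,z)\in\C\times\C\times\C^N$, with canonical pairs $(\Re\zeta,\Re\eta)$, $(\Im\zeta,\Im\eta)$ and $(\Re z_j,\Im z_j)$. Let $J$ be the corresponding symplectic matrix, so that Hamilton's equations read $\dot y=J\nabla h(y)$.

The map $\Sigma(z)=(z_2,\dots,z_N,iz_1)$ is unitary, so $\Sigma=e^{-i\mathsf q}$ for a positive definite Hermitian matrix $\mathsf q$. Thus $\Sigma$ is the time-one map of the Hamiltonian $q(z)=\langle\mathsf qz,z\rangle/2$. For a large constant $K$, to be chosen later, let
\begin{equation}\label{eq:h}
h(\zeta,\eta,z)=\pi\Re\bigl(\bar\eta(1+\zeta^2)\bigr)+q(z)+\tfrac K4\,(\Im\zeta)\,|1+z_1|^4.
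\end{equation}

To stay in step three we express $h$ through quadratic polynomials in four more variables $v_1,\dots,v_4$. Set
\begin{gather*}
r_1=\Re(\zeta^2),\quad r_2=\Im(\zeta^2),\quad r_3=|z_1|^2+2\Re z_1,\quad r_4=(1+v_3)\Im\zeta,\\
r_0=\pi\bigl((1+v_1)\Re\eta+v_2\Im\eta\bigr)+q(z)+\tfrac K4(1+v_3)v_4.
\end{gather*}
Then $r_0=h$ on the graph $\{v_l=r_l,\ l=1,\dots,4\}$. The terms of $r_0$ and of $v_l-r_l$ form the families
\begin{gather*}
\cR_0=\{\Re\eta,\ v_4,\ v_1\Re\eta,\ v_2\Im\eta,\ v_3v_4,\ q\},\quad
\cR_1=\{v_1,\Re(\zeta^2)\},\\
\cR_2=\{v_2,\Im(\zeta^2)\},\quad
\cR_3=\{v_3,\Re z_1,|z_1|^2\},\quad
\cR_4=\{v_4,\Im\zeta,v_3\Im\zeta\}.
\end{gather*}

Take variables $x_0\in\R$, $x=(\zeta,\eta,z)\in\R^{2n}$ and $v\in\R^4$ of weight $1$, a variable $u$ of weight $2$, and variables $u_{l,r}$ of weight $1+\deg r$ for $0\leq l\leq4$ and $r\in\cR_l$. For $1\leq j\leq2n$ and $1\leq l\leq4$ let
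\begin{gather*}
X_0=\partial_{x_0}+\sum_{r\in\cR_0}r\,\partial_{u_{0,r}},\qquad
X_j=\partial_{x_j}-\tfrac12(Jx)_j\,\partial_u,\\
V_l=\partial_{v_l},\qquad Y_l=\sum_{r\in\cR_l}r\,\partial_{u_{l,r}}.
\end{gather*}
These vector fields are homogeneous of degree $-1$, so they generate a stratified Lie algebra $\lie g$. Let $G_N$ be the associated simply connected group. It does not depend on $K$.

\begin{lem}\label{lem:dim}
The group $G_N$ has step $3$. Moreover $\dim\lie g_1=2N+13$, $2N\leq\dim\lie g_2\leq2N+23$ and $\dim\lie g_3\leq8$.
\end{lem}
\begin{proof}
The second layer lies in the span of $\partial_u$ and of the fields $(\partial r)\,\partial_{u_{l,r}}$, where $\partial$ is a first derivative in $(x,v)$. The eight linear terms contribute one dimension each, $q$ contributes $2N$, and the other seven quadratic terms contribute two each. The $\partial_{u_{0,q}}$-components of the brackets $[X_j,X_0]$ span a space of dimension $2N$. The third layer is nonzero and lies in the span of the eight $\partial_{u_{l,r}}$ with $\deg r=2$. It is central.
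\end{proof}

This gives the bounds for $d$ and $Q$ in Theorem \ref{thm:main}. Now introduce a small parameter $\delta>0$ and put
\[
M=10^4N,\qquad T=\delta^{-M},\qquad \ell=\delta^{-5}T,\qquad \hat v_l=v_l/(\delta^lT).
\]
Replacing $\partial_u$ by $i$ and each $\partial_{u_{l,r}}$ by a suitable imaginary constant, we obtain a unitary representation $\varpi$ of $G_N$ on $L^2(\R^{1+2n+4})$. With $D=-i\partial$, the constants are chosen so that $-i\,d\varpi$ maps $X_0$, $X_j$, $V_l$, $Y_l$ to
\[
Z=D_{x_0}+A,\qquad D_{x_j}-\tfrac12(Jx)_j,\qquad D_{v_l},\qquad \tilde v_l
\]
respectively, where
\[
A=\delta^5T\,r_0(x/T,\hat v),\qquad \tilde v_l=v_l-\delta^lT\,r_l(x/T,\hat v).
\]

Split $x=(x',x'')$, where $x'=(\zeta,\eta,z_1)\in\R^6$. If $g=\exp X$, then $\varpi(g)$ is the exponential of a constant vector field plus an imaginary quadratic polynomial. Integrating along the vector field gives
\begin{equation}\label{eq:rep}
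\begin{gathered}
\varpi(g)\Psi(x_0,x,v)=e^{i\theta_g(x,v)}\,\Psi(x_0+a_0,x+a,v+a'),\\
\theta_g(x,v)=(a_0/\ell)\,q(x)+\langle\xi_g,x\rangle+\theta_g'(x',v),
\end{gathered}
\end{equation}
with $a_0,a,a',\xi_g$ and the real function $\theta'_g$ depending on $g$.

Fix any homogeneous sub-Laplacian $\opL$ on $G_N$, and let $H$ be the self-adjoint closure of $d\varpi(\opL)$. For $F\in C_c^\infty((0,\infty))$ the convolution kernel $\Kern_{F(\opL)}$ is a Schwartz function \cite{Hu}, it is invariant under $g\mapsto g^{-1}$, and
\begin{equation}\label{eq:transfer}
F(H)=\int_{G_N}\Kern_{F(\opL)}(g)\,\varpi(g)\,dg
\end{equation}
(see, e.g., \cite[Proposition 1.5]{MRT}). Since $\opL$ is a positive definite quadratic form in the generators,
\[
H=\alpha Z^2+Z\beta+\beta Z+H_\perp.
\]
Here $\alpha>0$, while $\beta$ and $H_\perp$ are symmetric and are respectively linear and quadratic in the generators other than $Z$.

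We pass to the coordinates $(x,\tilde v)$. This change of variables is a triangular polynomial automorphism preserving Lebesgue measure, and $\tilde v$ depends only on $(x',v)$. In the new coordinates set
\[
\kappa=D_x-\tfrac12Jx,\qquad c=x-J\kappa,\qquad \hat y=c/T.
\]
Then $[\kappa_j,\kappa_k]=-iJ_{jk}$, $[c_j,c_k]=iJ_{jk}$ and $[c_j,\kappa_k]=0$. A fixed metaplectic operator therefore identifies $L^2(\R^{2n+4})$ with $L^2(\R^n)\otimes L^2(\R^{n+4})$. The $c_j$ are the canonical operators of the first factor, and $\kappa,\tilde v,D_{\tilde v}$ are those of the second. For a polynomial $a$, we write $a(\hat y)$ for its Weyl quantization.

Let $\cA$ be the algebra generated by $\hat y$ and by $\delta$, regarded as an indeterminate with $[\hat y_j,\hat y_k]=i\delta^{2M}J_{jk}$. Let $\cB$ be generated by $\cA$ and $\kappa,\tilde v,D_{\tilde v}$. We write $\equiv$ for congruence modulo $\delta$. We have
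\[
x/T=\hat y+\delta^MJ\kappa,\qquad \hat v_l=r_l(x/T,\hat v)+\delta^{M-l}\tilde v_l.
\]
By the chain rule, the generators other than $Z$ belong to $\cB$ and are congruent to $\kappa_j$, $D_{\tilde v_l}$ and $\tilde v_l$. Moreover
\begin{equation}\label{eq:A}
A=\delta^5T\,h(\hat y)+\delta A_1,\qquad A_1\in\cB.
\end{equation}

Consequently, for real $\xi$, the operator $\alpha\xi^2+2\xi\beta+H_\perp$ is congruent to an operator $H(\xi)$ on the second factor. Completing the square shows that $H(\xi)$ is a phase space translate of the harmonic oscillator $H(0)$ plus a positive multiple of $\xi^2$. Let $E>0$ be the lowest eigenvalue of $H(1)$. It is simple, with a normalized eigenfunction $e_0$ in the Schwartz space $\mathcal S$, and
\[
\nu=\langle H'(1)e_0,e_0\rangle>0.
\]
The operator $H(1)-E$ is invertible on $\mathcal S\cap e_0^\perp$.

We regard the elements of $\cM=\cA\otimes\mathcal S$ as operators from the first factor to the tensor product. Given a polynomial $R(y,\delta)$ divisible by $\delta$, define
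\begin{gather*}
P=\delta^5T\,h(\hat y)-1+R(\hat y),\qquad \cD W=AW-WP,\\
\cH W=\alpha\cD^2W+\cD(\beta W)+\beta\cD W+H_\perp W\qquad(W\in\cM).
\end{gather*}
If $f=f(x_0)$ solves $D_{x_0}f=-Pf$, then $Z(Wf)=(\cD W)f$ and $H(Wf)=(\cH W)f$. By \eqref{eq:A},
\begin{equation}\label{eq:D}
\cD W=W+\delta^5T\,[h(\hat y),W]+\delta A_1W-WR(\hat y).
\end{equation}
The commutator is divisible by $\delta^{2M}$. So $\cD$ and $\cH$ preserve $\cM$, and $\cD\equiv1$, $\cH\equiv H(1)$.

\begin{prp}\label{prp:adiabatic}
There exist a real polynomial $R$ divisible by $\delta$ and $W\in\cM$ such that $W\equiv1\otimes e_0$ and $(\cH-E)W\in\delta^{3M}\cM$.
\end{prp}
\begin{proof}
We first solve $(\cH-E)W=0$ in formal power series in $\delta$, starting from $W=1\otimes e_0$ and $R=0$. Let $j\geq1$, and add $\delta^jW_j$ to $W$ and $\delta^jR_j$ to $R$. By \eqref{eq:D}, modulo $\delta^{j+1}$ this changes $(\cH-E)W$ by
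\[
\delta^j\bigl((H(1)-E)W_j-R_j(\hat y)\otimes H'(1)e_0\bigr).
\]
Since $\nu\neq0$, we can choose $R_j$ to cancel the $e_0$-component of an error of order $\delta^j$, and then $W_j$ to cancel the rest.

It remains to make $R$ real. Put $W'=\alpha\cD W+\beta W$ and $\cJ=W^*W'+W'^*W$. Then $\cJ$ is symmetric and $\cJ\equiv\nu$. The equation says that $\cD W'=-\beta\cD W-(H_\perp-E)W$. Hence
\begin{align*}
\cJ P&=W^*(AW'-\cD W')+W'^*(AW-\cD W)\\
&=W^*AW'+W'^*AW-\alpha(\cD W)^*\cD W+W^*(H_\perp-E)W,
\end{align*}
which is symmetric. Let $I=(\cJ/\nu)^{1/2}$, defined by the binomial series, and replace $W$ and $P$ by $WI^{-1}$ and $IPI^{-1}$. The equation is preserved. The new $P$ has the required form, because $T[h(\hat y),I]$ is divisible by $\delta^M$. It is symmetric, being equal to $\nu^{-1}I^{-1}(\cJ P)I^{-1}$, so its Weyl symbol is real. Finally, truncate both series at order $3M$.
\end{proof}

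We fix these $W$, $R$ and $P$. Note that
\begin{equation}\label{eq:P}
\ell P=T^2h(c/T)+\delta^{-5}T\,R(c/T)-\ell.
\end{equation}

\section{The duality argument}\label{sec:duality}

From now on $\delta\to0$. Constants may depend on $N$, $K$, $\opL$ and the cutoffs. We write $a\lessapprox b$ if $a\leq C(\log T)^Cb$, and call a quantity \emph{negligible} if it is $O(T^{-k})$ for every $k$. Every power of $\log T$ is $o(\delta^{-1})$.

Let $\phi_0$ be the normalized ground state of $|c|^2$. For $y\in\R^{2n}$ let $\phi_y=e^{iT\langle Jy,c\rangle}\phi_0$ be the coherent state centred at $\hat y=y$. With $d\mu=(T^2/2\pi)^n\,dy$, we have $f=\int\langle f,\phi_y\rangle\phi_y\,d\mu(y)$. For this and other standard facts on phase space analysis see \cite{Fo}.

Let $\Pi$ be the spectral projection of $|c|^2$ onto $[0,T^2\log^4T]$. On its range, every fixed element of $\cA$ or $\cM$ has norm $\lessapprox1$. Call $f$ \emph{localized} if $f=\Pi f$ and the component of $f$ on which $|c|^2>\frac12T^2\log^4T$ is negligible. A polynomial in $c$ moves the spectral parameter of $|c|^2$ by a bounded amount. So, when fixed polynomials act on a localized $f$, factors $\Pi$ can be inserted or removed at a negligible cost.

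The spectral distribution of $|c|^2$ in the state $\phi_y$ is of Poisson type. Hence, for $|y|\leq C\log T$, the function $\Pi\phi_y$ is localized and $\phi_y-\Pi\phi_y$ is negligible in every Schwartz seminorm.

Define unitary operators and wave packets by
\[
U(s)=\exp(-is\ell\,\Pi P\Pi),\qquad f_w(s)=U(s)\Pi\phi_w,
\]
and put $\vartheta=1/(100N)$. The following statement contains all the dynamical input.

\begin{prp}\label{prp:spread}
There is an absolute constant $c_0\in(0,1/2]$ such that the following holds for $K$ large and $\delta$ small. Let $L$ be a positive multiple of $50$ with $(3K)^L\leq T^{1-\vartheta}$. Then there is a finite set $\cW\subseteq\R^{2n}$, with $\#\cW\geq(c_0K)^{2NL}$, that has these properties.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item For $w\in\cW$ and $|s|\leq NL+1$, the function $f_w(s)$ is localized and has norm $1+o(1)$.
\item If $|s_\pm\mp NL|\leq1$, there is a function $b(y,y')$, supported in $|y|,|y'|\leq C\log T$ and satisfying $|b|\leq\delta^{-1400n}(K/2)^{-NL}$, such that
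\[
\sum_{w\in\cW}\langle Xf_w(s_-),f_w(s_+)\rangle=\iint b(y,y')\,\langle X\phi_y,\phi_{y'}\rangle\,d\mu(y)\,d\mu(y')
\]
for all operators $X$ with $\|X\|\leq1$, up to a negligible error.
\end{enumerate}
All bounds are uniform in $L$, $w$, $s$, $s_\pm$ and $X$.
\end{prp}

We prove this in Sections \ref{sec:dynamics} and \ref{sec:packets}, and first derive the main results from it. Fix a real $\chi_0\in C_c^\infty((-1,1))$ with $\|\chi_0\|_2=1$. For $w\in\cW$ define functions on $\R^{1+2n+4}$ by
\[
\Psi_w^\pm(x_0)=\ell^{-1/2}\,\chi_0(x_0/\ell\mp NL)\,Wf_w(x_0/\ell).
\]
Since $W\equiv1\otimes e_0$, they have norm $1+o(1)$.

\begin{lem}\label{lem:transport}
Let $t=2NL\ell/\nu$. Uniformly in $w\in\cW$,
\[
\|e^{-it(H-E)}\Psi_w^--\Psi_w^+\|=o(1),\qquad \|(H-E)\Psi_w^-\|\lessapprox\ell^{-1}.
\]
\end{lem}
\begin{proof}
Let $e_1\in\mathcal S$ solve $(H(1)-E)e_1=i(H'(1)-\nu)e_0$. Write $f=f_w(x_0/\ell)$. For $0\leq t'\leq t$ put $\omega=(x_0-\nu t')/\ell+NL$ and
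\[
\Psi(t')=\ell^{-1/2}\bigl(\chi_0(\omega)\,Wf+\ell^{-1}\chi_0'(\omega)\,f\otimes e_1\bigr).
\]
This is a Schwartz function, and $f$ is localized on its support. So $D_{x_0}f=-Pf$ holds there up to errors that remain negligible after one more differentiation. For any $\psi$,
\[
H(\chi_0(\omega)\psi)=\chi_0(\omega)H\psi-2i\ell^{-1}\chi_0'(\omega)(\alpha Z+\beta)\psi-\alpha\ell^{-2}\chi_0''(\omega)\psi.
\]
We also have $2(\alpha\cD+\beta)W\equiv1\otimes H'(1)e_0$ and $\cH\equiv H(1)$. With Proposition \ref{prp:adiabatic}, these facts give the second estimate. They also give
\[
(i\partial_{t'}-H+E)\Psi=\ell^{-3/2}\chi_0'(\omega)\,f\otimes\bigl(i(H'(1)-\nu)e_0-(H(1)-E)e_1\bigr)
\]
up to an error of norm $\lessapprox\delta/\ell$. The right-hand side vanishes by the choice of $e_1$. Since $t\lessapprox\ell$, Duhamel's formula gives $\|e^{-it(H-E)}\Psi(0)-\Psi(t)\|\lessapprox\delta$. Finally $\Psi(0)-\Psi^-_w$ and $\Psi(t)-\Psi_w^+$ are $O(\ell^{-1})$.
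\end{proof}

The next lemma expresses the fact that a group element determines both endpoints of a trajectory, except for the six coordinates $x'$.

\begin{lem}\label{lem:coefficients}
Uniformly in $g\in G_N$,
\[
\Bigl|\sum_{w\in\cW}\langle\varpi(g)\Psi_w^-,\Psi_w^+\rangle\Bigr|\lessapprox T^6\,\delta^{-1400n}(K/2)^{-NL}.
\]
\end{lem}
\begin{proof}
Use the notation of \eqref{eq:rep}. The sum vanishes unless $|a_0/\ell+2NL|\leq2$, so we may assume $1\leq|a_0/\ell|\lessapprox1$. Let $\varpi'(g)$ be the unitary operator on $L^2(\R^{2n+4})$ obtained by omitting the translation in $x_0$. For each fixed $x_0$, apply Proposition \ref{prp:spread}(ii) to $(W\Pi)^*\varpi'(g)W\Pi$, whose norm is $\lessapprox1$. It then suffices to prove that
\begin{equation}\label{eq:pairs}
\iint_{|y|,|y'|\leq C\log T}|\langle\varpi'(g)W\phi_y,W\phi_{y'}\rangle|\,d\mu(y)\,d\mu(y')\lessapprox T^6.
\end{equation}

Let $Y=Ty$ and $Y'=Ty'$. Since $c=x/2-JD_x$, we have
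\[
W\phi_y(x,\tilde v)=e^{i\langle JY,x\rangle/2}\,\psi_y(x-Y,\tilde v),
\]
where each Schwartz seminorm of $\psi_y$ is $\lessapprox1$. Write $Y=Y'+a+\Delta$, and substitute $x=Y'+X$ in the inner product in \eqref{eq:pairs}. The amplitude becomes $\psi_y(X-\Delta,\cdot)\,\overline{\psi_{y'}(X,\tilde v)}$, and the second arguments do not depend on $X''$. Up to terms independent of $X''$, the phase is
\[
\langle\Xi,X''\rangle+(a_0/\ell)\,q(X)+\tfrac12\langle J\Delta,X\rangle,
\qquad
\Xi=\bigl((a_0/\ell)\nabla q(Y')+\xi_g+\tfrac12Ja\bigr)''.
\]

Integrate by parts in $X''$ against $e^{i\langle\Xi,X''\rangle}$, and then integrate absolute values in all variables. For every $k$, the inner product is
\[
\lessapprox(1+|\Delta|)^{-k}(1+|\Xi|)^{-k}.
\]
The first factor is integrable in $Y$. Since $q$ is positive definite, the second is integrable in the last $2N-2$ coordinates of $Y'$, uniformly in the others. The remaining six coordinates range over a ball of radius $CT\log T$. This proves \eqref{eq:pairs}.
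\end{proof}

\begin{thm}\label{thm:l1}
Let $\gamma>0$ and $0\neq\chi\in C_c^\infty((0,\infty))$. For all large $t$,
\[
\|\Kern_{e^{it\opL^\gamma}\chi(\opL)}\|_1\gtrsim t^{3N-7}.
\]
\end{thm}
\begin{proof}
By homogeneity we may assume $\chi(E)\neq0$. After conjugating and rescaling $t$, it suffices to consider
\[
F(\lambda)=\exp\bigl(-it\lambda^\gamma/(\gamma E^{\gamma-1})\bigr)\chi(\lambda).
\]

Fix $K$ so large that Proposition \ref{prp:spread} applies and $c_0K\geq(3K)^{1-\vartheta}$. Let $L$ be the largest multiple of $50$ with $(3K)^L\leq t^{1-2\vartheta}$, and define $\delta$ by $t=2NL\ell/\nu$. Since $T=\ell^{M/(M+5)}$, we have $t^{1-\vartheta}\leq T\leq t$ for large $t$. Hence $(3K)^L\leq T^{1-\vartheta}$.

By Taylor's formula there is a unimodular constant $\epsilon_t$ with
\[
|F(\lambda)-\epsilon_t\chi(E)e^{-it(\lambda-E)}|\lesssim t^{1/2}|\lambda-E|\qquad(\lambda\geq0).
\]
Lemma \ref{lem:transport} now gives $\langle F(H)\Psi_w^-,\Psi_w^+\rangle=\epsilon_t\chi(E)+o(1)$, uniformly in $w$. Sum over $w$, and apply \eqref{eq:transfer} and Lemma \ref{lem:coefficients}:
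\[
(c_0K)^{2NL}\lesssim\|\Kern_{F(\opL)}\|_1\;T^6\,\delta^{-1400n-1}(K/2)^{-NL}.
\]
We have $\delta^{-1400n-1}\leq T^{3/10}$ and $(c_0K)^{3NL}\gtrsim t^{3N(1-3\vartheta)}\geq t^{3N-1/10}$. Since $c_0\leq1/2$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:lp}]
Let $|\cdot|$ be a homogeneous norm. For $F$ supported in a fixed compact subset of $(0,\infty)$ and $s>a\geq0$, \cite[Lemma 1.2]{MaMe} gives
\begin{equation}\label{eq:weighted}
\|(1+|\cdot|)^a\,\Kern_{F(\opL)}\|_2\lesssim\|F\|_{L^2_s}.
\end{equation}
Let $F_t(\lambda)=e^{it\lambda^\gamma}\chi(\lambda)$ and $\epsilon>0$. Take $a$ large in \eqref{eq:weighted} and use the Cauchy--Schwarz inequality. This shows that the integral of $|\Kern_{F_t(\opL)}|$ over $\{|g|>t^{1+\epsilon}\}$ is $O(t^{-k})$ for every $k$. For $p\in[1,2]$, Theorem \ref{thm:l1} and H\"older's inequality then give
\[
\|\Kern_{F_t(\opL)}\|_p\gtrsim t^{3N-7-(1+\epsilon)Q(1-1/p)}.
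\]

If $\tilde\chi\in C_c^\infty((0,\infty))$ equals $1$ on the support of $\chi$, then $\Kern_{F_t(\opL)}=F_t(\opL)\Kern_{\tilde\chi(\opL)}$. So the same lower bound holds for $\|F_t(\opL)\|_{p\to p}$. By Lemma \ref{lem:dim}, $3N-7\geq Q/2-48.5$. This proves Theorem \ref{thm:lp}(i) for $p\leq2$, and duality gives the other cases.

Since $\|F_t\|_{L^\infty_{s,\mathrm{sloc}}}\lesssim t^s$, letting $p\to1$ gives $\thr_-(\opL)\geq Q/2-49$. With Theorem \ref{thm:cmm}, this proves Theorem \ref{thm:main}.

Finally, for $\lambda\geq0$ we have $F_t(\lambda)=c_\alpha\int_0^\infty F_t^{(\alpha+1)}(r)\,r^\alpha(1-\lambda/r)_+^\alpha\,dr$. Here $F_t^{(\alpha+1)}$ is the Weyl fractional derivative, which vanishes to the right of the support of $\chi$. If $(1-\opL)_+^\alpha$ is bounded on $L^p$, homogeneity gives
\[
\|F_t(\opL)\|_{p\to p}\lesssim\|F_t\|_{L^2_{\alpha+1}}\lesssim t^{\alpha+1}.
\]
So (ii) follows from (i).
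\end{proof}

The statement on products in the introduction follows in the same way. The projection $G_N\times G'\to G_N$ maps a sub-Laplacian to a sub-Laplacian and does not increase $L^1$ norms of kernels. So Theorem \ref{thm:l1} holds on $G_N\times G'$, and $\thr_-\geq3N-7$ there.

\section{Hyperbolic orbits of the reduced Hamiltonian}\label{sec:dynamics}

In the Hamiltonian \eqref{eq:h}, the variable $\zeta$ acts as a clock. Once per period it applies a strong twist to $z_1$, and between the twists $q$ moves the next coordinate into first place. We begin with the idealized version of this process.

The time-one map of $K|1+z|^4/4$ on $\C$ is
\[
\tau(z)=e^{-iK|1+z|^2}(1+z)-1.
\]
Let $\sigma=i\tau$, and let $\tau_1$ be the map of $\C^N$ that applies $\tau$ to the first coordinate. Then $(\Sigma\tau_1)^N=\sigma^{\times N}$, the map that applies $\sigma$ to every coordinate.

Let $\cU$ be the open set of invertible real linear maps $\mathsf D$ of $\C^N$ such that $\|\mathsf D^{\pm1}\|<3K$ and, whenever $\xi'=\mathsf D\xi\neq0$,
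\begin{equation}\label{eq:cross}
|\Re\xi|<\tfrac14|\Im\xi|+\tfrac1K|\Re\xi'|,\qquad
|\Im\xi'|<\tfrac14|\Re\xi'|+\tfrac1K|\Im\xi|.
\end{equation}
For $K\geq4$ these inequalities imply
\begin{equation}\label{eq:cone}
|\Im\xi|\leq|\Re\xi|\quad\Longrightarrow\quad|\Im\xi'|\leq\tfrac12|\Re\xi'|\ \text{ and }\ |\Re\xi'|\geq\tfrac K2|\Re\xi|.
\end{equation}
The definition is unchanged if we replace $\mathsf D$ by $\mathsf D^{-1}$ and exchange $\Re$ and $\Im$. By the cone criterion \cite[Corollary 6.4.8]{KH}, a compact invariant set on which the differential of a map lies in $\cU$ is hyperbolic.

\begin{lem}\label{lem:horseshoe}
There is an absolute constant $c_0\in(0,1/2]$ such that, for large $K$, the map $\sigma^{\times N}$ has a compact invariant set $\Lambda_0$ on which its differential lies in $\cU$. For every $L$, this set contains at least $(c_0K)^{2NL}$ points, any two of which have $j$th iterates at distance at least $1/K$ for some $|j|\leq L$.
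\end{lem}
\begin{proof}
The equation
\[
e^{a'+i\theta'}-1=i\,(e^{a+i\theta}-1)
\]
linearizes at the origin to $a'=-\theta$, $\theta'=a$. So, for $|a|,|a'|\leq a_*$, it has a smooth solution $\theta=\theta_+(a,a')$, $\theta'=\theta_-(a,a')$ vanishing at the origin. Take the absolute constant $a_*\leq1$ so small that $|\theta_\pm|\leq1/2$ and both sides of the equation have modulus at most $1/100$.

For large $K$ there are at least $c_0K$ integers $m$ with $|\log(2\pi m/K)|\leq a_*$, where $c_0=a_*/4$. Given a sequence $(m_j)_{j\in\Z}$ of such integers, consider the system
\[
a_j=\tfrac12\log\frac{2\pi m_j+\theta_-(a_{j-1},a_j)-\theta_+(a_j,a_{j+1})}{K}\qquad(j\in\Z).
\]
The right-hand side maps $[-a_*,a_*]^\Z$ into itself, with Lipschitz constant $O(1/K)$ in the supremum norm. So there is a unique solution. By uniqueness and compactness, it depends continuously on $(m_j)$ in the product topology.

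Put $z^{(j)}=e^{a_j+i\theta_-(a_{j-1},a_j)}-1$. Then $\tau(z^{(j)})=e^{a_j+i\theta_+(a_j,a_{j+1})}-1$, and hence $\sigma(z^{(j)})=z^{(j+1)}$. The points $z^{(0)}$ therefore form a compact invariant set. Let $\Lambda_0$ be its $N$th Cartesian power. Since $\bigl|K|1+z^{(j)}|^2-2\pi m_j\bigr|\leq1$, different values of $m_j$ give points $z^{(j)}$ at distance at least $1/K$. This proves the counting statement.

Finally,
\[
D\sigma(z)\xi=ie^{-iK|1+z|^2}\xi+2K\Re\bigl(\overline{(1+z)}\,\xi\bigr)\,(1+\tau(z)).
\]
Suppose $|z|,|\tau(z)|\leq1/100$. Then the real matrix $(d_{jk})$ of $D\sigma(z)$ has determinant $1$ and norm less than $3K$, with $d_{11}\geq3K/2$ and $|d_{12}|,|d_{21}|\leq d_{11}/10$. If $\xi'=D\sigma(z)\xi$, then
\[
\Re\xi=\frac{\Re\xi'-d_{12}\Im\xi}{d_{11}},\qquad\Im\xi'=\frac{d_{21}\Re\xi'+\Im\xi}{d_{11}}.
\]
Applying this in each coordinate gives \eqref{eq:cross}.
\end{proof}

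Now let $\Phi_s$ be the flow of $h$, and let $\Phi=\Phi_N$. The clock satisfies $\dot\zeta=\pi(1+\zeta^2)$, whose flow on the upper half-plane has period $1$. The equation for $z$ does not involve $\eta$. The equation for $\eta$ is affine, and its linear part is dual to the linearized equation for $\zeta$. So, wherever it is defined, $\Phi_s$ is affine in $\eta$, and
\begin{equation}\label{eq:skew}
\Phi(\zeta,\eta,z)=\bigl(\zeta,\ \eta+\Theta(\zeta,z),\ B_\zeta(z)\bigr)
\end{equation}
with $\Theta$ and $B$ smooth.

For small $\epsilon>0$ consider the solution $\zeta(s)=\tan(\pi(s+\frac12-\sqrt\epsilon)+i\epsilon)$. Its imaginary part
\[
\Im\zeta(s)=\frac{\sinh2\epsilon}{\cosh2\epsilon-\cos2\pi(s-\sqrt\epsilon)}
\]
is a Poisson kernel. It has integral $1$ over $[0,1]$, and its integral over $[0,2\sqrt\epsilon]$ tends to $1$ as $\epsilon\to0$. In the equation for $z$, the contribution of $q$ over $[0,2\sqrt\epsilon]$ and that of the quartic term over $[2\sqrt\epsilon,1]$ therefore both tend to zero. By Gronwall's inequality, the time-one map in $z$ converges to $\Sigma\tau_1$ in $C^1$ on compact sets. Hence $B_{\zeta(0)}\to\sigma^{\times N}$ in the same sense.

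A compact hyperbolic set persists under $C^1$-small perturbations, with a conjugacy arbitrarily close to the identity \cite[Theorem 18.2.1]{KH}. We can thus fix $\zeta_0=\zeta(0)$ so that $B_{\zeta_0}$ has a compact invariant set $\Lambda$ with the properties in Lemma \ref{lem:horseshoe}, except that $1/K$ is replaced by $1/(2K)$.

Put $\tilde\Lambda=\{\zeta_0\}\times\C\times\Lambda$. By \eqref{eq:skew}, the first and second derivatives of $\Phi^{\pm1}$ are bounded on a uniform neighbourhood of $\tilde\Lambda$. On the same neighbourhood,
\begin{equation}\label{eq:short}
|\Phi_s(\zeta,\eta,z)|+\|D\Phi_s(\zeta,\eta,z)\|\lesssim1+|\eta|\qquad(|s|\leq N).
\end{equation}
A \emph{$\rho$-chain} for $\Phi$ is a sequence $y_0,\dots,y_k$ with $|y_{j+1}-\Phi(y_j)|\leq\rho$.

\begin{lem}\label{lem:chains}
There are $\epsilon_0,C>0$ such that the following statements hold, for $\Phi$ and also for $\Phi^{-1}$.
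\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item Suppose $Ck^2\rho(3K)^k\leq\epsilon_0$. Let $(y_j)$ and $(\tilde y_j)$ be $\rho$-chains of length $k$ with $y_0=\tilde y_0$, and with all $y_j$ within $\epsilon_0$ of $\tilde\Lambda$. Then $|y_j-\tilde y_j|\leq Ck^2\rho(3K)^j$.
\item If in addition $y_k=\tilde y_k$, then $|y_j-\tilde y_j|\leq Ck^2\rho$.
\item If $y,\Phi(y),\dots,\Phi^k(y)$ are within $\epsilon_0$ of $\tilde\Lambda$ and $S=D\Phi^k(y)$, then
\[
\|S\|\leq C(3K)^k,\qquad\det(1+S^TS)\geq(K/2)^{2Nk}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:skew}, the $\zeta$-components of the two chains differ by at most $2k\rho$. Let $\xi_j$ be the difference of the $z$-components. As long as the chains are $\epsilon_0$-close,
\[
\xi_{j+1}=\mathsf D_j\xi_j+\varepsilon_j,\qquad|\varepsilon_j|\lesssim k\rho,
\]
where $\mathsf D_j$ is an average of $DB_\zeta$ over a short segment near $\Lambda$. If $\epsilon_0$ is small, then $\mathsf D_j\in\cU$. Thus $|\xi_j|\lesssim k\rho(3K)^j$. The difference of the $\eta$-components changes at each step by $O(k\rho+|\xi_j|)$. Induction on $j$ proves (i).

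In (ii) we have $\xi_0=\xi_k=0$. Let $\mathsf m$ be the largest of the numbers $|\Re\xi_j|$ and $|\Im\xi_j|$. Applying \eqref{eq:cross} to $\xi_j$ and $\xi_{j+1}-\varepsilon_j$ gives $\mathsf m\leq\mathsf m/2+2\max_j|\varepsilon_j|$. So $\mathsf m\lesssim k\rho$, and summation gives the bound for $\eta$.

The first bound in (iii) follows from the triangular form \eqref{eq:skew}. Consider the $N$-dimensional space of vectors $(0,0,\xi)$ with $\xi$ real. By \eqref{eq:cone}, $S$ expands each of them by at least $(K/2)^k$. Hence $S$ has $N$ singular values of at least this size.

The same proof applies to $\Phi^{-1}$, with $\Re$ and $\Im$ exchanged.
\end{proof}

\section{Spreading of wave packets}\label{sec:packets}

This section proves Proposition \ref{prp:spread}. We first treat time intervals on which the flow expands by only a small power of $T$, and then compose fifty of them.

Let $y(s)=\Phi_s(y)$ and $S(s)=D\Phi_s(y)$. Let $b(s)$ solve
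\begin{equation}\label{eq:b}
\dot b=Jh''(y(s))\,b+\delta^{-5}J\nabla R(y(s)),\qquad b(0)=0.
\end{equation}
Define $\Gamma_s(y)$ to be the set of points
\begin{equation}\label{eq:Gamma}
y'=y(s)+T^{-1}\bigl(b(s)+S(s)Y_1+Y_2\bigr),\qquad|Y_1|^2+|Y_2|^2\leq\log^2T.
\end{equation}

\begin{lem}\label{lem:step}
Suppose that $|s|,|y(s)|\leq C\log T$ and $\|S(s)\|\leq T^{1/40}$ on an interval containing $0$. Then, on this interval and up to a negligible error in $L^2$,
\[
U(s)\phi_y=\int_{\Gamma_s(y)}k_s(y',y)\,\phi_{y'}\,d\mu(y'),
\]
where $k_s(y',y)=\langle U(s)\phi_y,\phi_{y'}\rangle$. Moreover $|k_s(y',y)|\lesssim\det(1+S(s)^TS(s))^{-1/4}$.
\end{lem}
\begin{proof}
A symplectic matrix and its inverse have the same norm. So \eqref{eq:b} gives $|b(s)|\lessapprox\delta^{-5}T^{1/20}$, and hence $|b(s)|\leq T^{1/16}$.

Expand \eqref{eq:P} in powers of $c-Ty(s)$. Let $Q_s$ consist of the scalar terms, the linear terms, and the quadratic term coming from $h$. The remainder consists of terms of degree $j\geq3$ with coefficients $\lessapprox T^{2-j}$, and of terms of degree $j\geq2$ with coefficients $\lessapprox\delta^{-5}T^{1-j}$.

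The propagator $V(s)$ of $Q_s$ is a metaplectic operator composed with a phase space translation. It quantizes the affine map
\[
Y\mapsto Ty(s)+b(s)+S(s)(Y-Ty).
\]
Conjugation by $V(s)$ therefore replaces $c-Ty(s)$ in the remainder by $b(s)+S(s)(c-Ty)$. The result is a polynomial in $c-Ty$ of bounded degree, with coefficients $O(T^{-3/4})$.

Take the Dyson series for this polynomial, applied to $\phi_y$, and truncate it at order $k$. We obtain $\psi(s)$, a combination of a bounded number of Hermite functions centred at $Ty$, with bounded coefficients. It satisfies $\psi(0)=\phi_y$ and
\[
\|(i\partial_s-\ell P)V(s)\psi(s)\|\lesssim T^{-k/2}.
\]

The Wigner function of $\psi(s)$ is $O(e^{-|Y-Ty|^2/2})$, and $V(s)$ transports it by the affine map above. Write $S=S(s)$ and $Y=T(y'-y(s))-b(s)$. Moyal's identity gives
\begin{align*}
|\langle V(s)\psi(s),\phi_{y'}\rangle|^2&\lesssim\int e^{-(|Y_1|^2+|Y-SY_1|^2)/2}\,dY_1\\
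&=(2\pi)^n\det(1+S^TS)^{-1/2}\,e^{-\Delta(Y)/2},
\end{align*}
where $\Delta(Y)=\min_{Y_1}(|Y_1|^2+|Y-SY_1|^2)=\langle(1+SS^T)^{-1}Y,Y\rangle$.

Now $\Gamma_s(y)=\{\Delta\leq\log^2T\}$. So the part of the coherent state expansion of $V(s)\psi(s)$ outside $\Gamma_s(y)$ is negligible in every Schwartz seminorm. Since $\Gamma_s(y)$ lies in a ball of radius $O(\log T)$, we may replace $P$ by $\Pi P\Pi$ in the equation. Duhamel's formula gives
\[
\|U(s)\phi_y-V(s)\psi(s)\|\lessapprox T^{-k/2}.
\]
The determinant and $\mu(\Gamma_s(y))$ are bounded by fixed powers of $T$, and $k$ is arbitrary. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:spread}]
Choose $\lceil(c_0K)^{2NL}\rceil$ points $z\in\Lambda$ whose orbits are pairwise separated by $1/(2K)$ at some time $|j|\leq L$. Let $\cW$ consist of the corresponding points $(\zeta_0,0,z)$. Put $m=L/50$ and $\rho=\delta^{-6}/T$. Then
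\begin{equation}\label{eq:small}
L^2\rho(3K)^L\to0,\qquad(3K)^m\leq T^{1/50}.
\end{equation}

Call $(y_0,\dots,y_j)$, with $j\leq50$, a \emph{path} from $w\in\cW$ if $y_0=w$ and $y_{i+1}\in\Gamma_{mN}(y_i)$ for each $i<j$. We claim that every path is the sequence of $m$th terms of a $\rho$-chain, and that Lemma \ref{lem:step} applies at each step.

Suppose that this holds for a path ending at $y=y_j$, with $j<50$. Prolong its chain by the first $m$ iterates of $y$. By Lemma \ref{lem:chains}(i) and \eqref{eq:small}, the prolonged chain stays within $o(1)$ of the orbit of $w$. In particular $|\eta|\lesssim L\lesssim\log T$ along it. By Lemma \ref{lem:chains}(iii) and \eqref{eq:short}, Lemma \ref{lem:step} applies to $y$ for $0\leq s\leq mN$, and
\begin{equation}\label{eq:amplitude}
|k_{mN}(y',y)|\lesssim(K/2)^{-Nm/2}.
\end{equation}

Let $y'\in\Gamma_{mN}(y)$ be given by \eqref{eq:Gamma}, and put $\xi(s)=T^{-1}(b(s)+S(s)Y_1)$. Then $|\xi(s)|\leq T^{-9/10}$. By \eqref{eq:b} and \eqref{eq:short},
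\[
|\xi((i+1)N)-D\Phi(y(iN))\,\xi(iN)|\lessapprox\delta^{-5}/T.
\]
By Taylor's formula, the points $y(iN)+\xi(iN)$, $0\leq i\leq m$, form a chain with errors $\lessapprox\delta^{-5}/T$. Replacing its endpoints by $y$ and $y'$ adds errors $O(T^{-1}\log T)$. We obtain a $\rho$-chain from $y$ to $y'$, which proves the claim.

Lemma \ref{lem:step} also applies at $y_{50}$ for $|s|\leq1$, by \eqref{eq:short}. Everything holds equally for negative times, with $\Phi^{-1}$ in place of $\Phi$. Apply Lemma \ref{lem:step} at most $51$ times. This represents $f_w(s)$, for $|s|\leq NL+1$ and up to a negligible error, as an integral of coherent states $\phi_y$ with $|y|\leq C\log T$ and polynomially bounded density. Part (i) follows.

In particular, up to negligible errors,
\[
f_w(\pm NL)=\int a_w^\pm(y)\,\phi_y\,d\mu(y).
\]
Here $a_w^+(y)$ is the integral of $\prod_{i=0}^{49}k_{mN}(y_{i+1},y_i)$ over the paths from $w$ with $y_{50}=y$, and $a_w^-$ is defined in the same way for negative times. By Lemma \ref{lem:chains}(ii), for given endpoints each of $y_1,\dots,y_{49}$ lies in a ball of radius $CL^2\rho$. Such a ball has $\mu$-measure at most $\delta^{-14n}$. So \eqref{eq:amplitude} gives
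\begin{equation}\label{eq:flat}
|a_w^\pm(y)|\lesssim\delta^{-686n}(K/2)^{-NL/2}.
\end{equation}

We next show that, for each pair $(y,y')$, at most one $w\in\cW$ has $a_w^-(y)a_w^+(y')\neq0$. Suppose that both $w$ and $\tilde w$ do. There are then $\rho$-chains of length $L$ from $w$ and from $\tilde w$ to $y'$, and they stay within $o(1)$ of the forward orbits of $w$ and $\tilde w$ respectively. Read backwards, they are $C\rho$-chains for $\Phi^{-1}$ with the same initial point. By Lemma \ref{lem:chains}(i) they are within $o(1)$ of each other. Hence
\[
|\Phi^j(w)-\Phi^j(\tilde w)|=o(1)
\]
for $0\leq j\leq L$. The chains ending at $y$ give the same for $-L\leq j\leq0$. By the choice of $\cW$, it follows that $w=\tilde w$.

Together with \eqref{eq:flat}, this gives
\[
\Bigl|\sum_{w\in\cW}a_w^-(y)\,\overline{a_w^+(y')}\Bigr|\lesssim\delta^{-1372n}(K/2)^{-NL}.
\]

It remains to pass from the times $\pm NL$ to $s_\pm$, by one more application of Lemma \ref{lem:step} on each side. For $|s|\leq1$ we have $|k_s|\leq1$, and $\Gamma_s(y)$ lies within $\rho$ of $\Phi_s(y)$. Since $\Phi_s$ preserves volume, the points $y$ for which $\Gamma_s(y)$ contains a given point have $\mu$-measure $O(\delta^{-12n})$. So the last bound is multiplied by $O(\delta^{-24n})$. Finally $\#\cW\leq T^{2N}$, so the sum of the errors is negligible. This proves (ii).
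\end{proof}

\begin{thebibliography}{MM26}

\bibitem[An]{An} N. Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008), 435--475.

\bibitem[AA]{AA} S. Aubry and G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Phys. D 43 (1990), 199--219.

\bibitem[Ch]{Ch} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991), 73--81.

\bibitem[CL]{CL} Y. Colin de Verdi\`ere and C. Letrouit, \emph{Propagation of well-prepared states along Martinet singular geodesics}, arXiv:2105.03305.

\bibitem[CR]{CR} M. Combescure and D. Robert, \emph{Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow}, Asymptot. Anal. 14 (1997), 377--404.

\bibitem[CNT]{CNT} E. Cordero, F. Nicola and S. I. Trapasso, \emph{Dispersion, spreading and sparsity of Gabor wave packets for metaplectic and Schr\"odinger operators}, arXiv:2005.03911.

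\bibitem[Fo]{Fo} G. B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem[Ha]{Ha} E. Hakavuori, \emph{ODE trajectories as abnormal curves in Carnot groups}, arXiv:2006.09783.

\bibitem[HY]{HY} Z. Han and Z. Yang, \emph{A sharp spectral multiplier theorem on the Engel group}, arXiv:2610.08976.

\bibitem[He]{He} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. 65 (1993), 231--239.

\bibitem[Hu]{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984), 253--266.

\bibitem[KH]{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem[MM14]{MM14} A. Martini and D. M\"uller, \emph{Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups}, Proc. Lond. Math. Soc. 109 (2014), 1229--1263.

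\bibitem[MM16]{MM16} A. Martini and D. M\"uller, \emph{Spectral multipliers on $2$-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. 26 (2016), 680--702.

\bibitem[MM26]{MM26} A. Martini and D. M\"uller, \emph{Sharp $L^p$-bounds for the wave equation on the free two-step Carnot group on three generators}, arXiv:2612.39557.

\bibitem[MMN]{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023), 785--843.

\bibitem[MRT]{MRT} A. Martini, F. Ricci and L. Tolomeo, \emph{Convolution kernels versus spectral multipliers for sub-Laplacians on groups of polynomial growth}, J. Funct. Anal. 277 (2019), 1603--1638.

\bibitem[MaMe]{MaMe} G. Mauceri and S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoam. 6 (1990), 141--154.

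\bibitem[Mo]{Mo} R. Montgomery, \emph{Hearing the zero locus of a magnetic field}, Comm. Math. Phys. 168 (1995), 651--675.

\bibitem[MS]{MS} D. M\"uller and E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. 73 (1994), 413--440.

\bibitem[NZ]{NZ} S. Nonnenmacher and M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009), 149--233.

\bibitem[PST]{PST} G. Panati, H. Spohn and S. Teufel, \emph{Space-adiabatic perturbation theory}, Adv. Theor. Math. Phys. 7 (2003), 145--204.

\bibitem[Sa]{Sa} N. Savale, \emph{Spectrum and abnormals in sub-Riemannian geometry: the 4D quasi-contact case}, arXiv:1909.00409.

\bibitem[Y]{Y} Z. Yang, \emph{Sharp spectral multiplier thresholds on two-step stratified Lie groups}, arXiv:2612.37612.

\end{thebibliography}

\end{document}
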